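\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{stheorem}{Theorem}[subsection]
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{squestion}[stheorem]{Question}
\newtheorem{sproblem}[stheorem]{Problem}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\col}{\mathrm{col}}

\begin{document}

\title{Cycle types of complete mappings and of orthomorphisms of large finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the cycle types of the orthomorphisms of every large enough finite field $\IF_q$: they are the types with exactly one fixed point and, if $q$ is even, no $2$-cycles. We also determine them for every large enough group of odd order. For an arbitrary large group $G$, we decide which cycle types with at most $|G|^{1-\delta}$ cycles of length at most $2$ belong to a complete mapping, and which to an orthomorphism. In particular, the Friedlander--Gordon--Tannenbaum conjecture extends to large nonabelian groups. These results are derived from a Hall--Paige theorem for labellings of graphs of bounded degree. The same method shows that for large $m$, every graph of bounded degree with $m$ edges decomposes $K_{2m+1}$ cyclically.
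\end{abstract}

\section{Introduction}\label{sec1}

\subsection{Background and main results}

Let $G$ be a finite group. A permutation $f$ of $G$ is a \emph{complete mapping} if $g\mapsto gf(g)$ is bijective, and an \emph{orthomorphism} if $g\mapsto g^{-1}f(g)$ is bijective. For a field, these terms refer to the additive group. The notions go back to Mann's work on orthogonal Latin squares \cite{Man}; see \cite{Eva18} for their theory. By the Hall--Paige conjecture \cite{HP}, proved in \cite{Wil,Eva09,BCCSZ}, such permutations exist precisely when $G$ satisfies the \emph{Hall--Paige condition}: its Sylow $2$-subgroups are trivial or noncyclic. Equivalently, the product of all elements of $G$ lies in the commutator subgroup $G'$.

With existence settled, one would like to know what these maps can look like as permutations. Bors and Wang \cite{BW} studied their parities and the permutation groups they generate. Parity is the coarsest piece of information carried by the cycle type, and behind it stands the following question.

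\begin{squestion}\label{mainQues}
Which conjugacy classes of $\Sym(G)$ contain a complete mapping, and which contain an orthomorphism?
\end{squestion}

Special cases have a long history. A group is R-sequenceable if it has an orthomorphism with a cycle of length $|G|-1$, and harmonious if it has a complete mapping with a single cycle. M\"uyesser and Pokrovskiy \cite{MPa} determined the large groups with either property. In 1981, Friedlander, Gordon and Tannenbaum \cite{FGT} conjectured that an abelian group satisfying the Hall--Paige condition has, for each divisor $\ell\geq2$ of $|G|-1$, an orthomorphism all of whose nontrivial cycles have length $\ell$. M\"uyesser \cite{Muy} proved this for large groups. He noted that his proof yields many further cycle types, and suggested that there should be versions for nonabelian groups and for complete mappings. For finite fields, families of cycle types were constructed algebraically in \cite{BWa,BWb}, and characteristic $2$ was investigated in \cite{SC}.

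Our first result answers Question \ref{mainQues} for the orthomorphisms of all large finite fields.

\begin{stheorem}\label{fieldTheo}
There are constants $q_0$ and $\eta>0$ such that the following hold for every prime power $q\geq q_0$ and every $\pi\in\Sym(\IF_q)$.
\begin{enumerate}
\item If $q$ is even, then $\pi$ is conjugate to an orthomorphism (equivalently, to a complete mapping) if and only if it has exactly one fixed point and no $2$-cycles.
\item If $q$ is odd, then $\pi$ is conjugate to an orthomorphism if and only if it has exactly one fixed point.
\item If $q$ is odd and $\pi$ moves at least $q^{1-\eta}$ points, then $\pi$ is conjugate to a complete mapping if and only if it has no $2$-cycles.
\end{enumerate}
\end{stheorem}

This follows from two theorems on general groups. The first shows that, when short cycles are not too numerous, the lengths of the other cycles are irrelevant.

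\begin{stheorem}\label{groupTheo}
Let $\delta>0$, and let $G$ be a group satisfying the Hall--Paige condition whose order $n$ is large enough in terms of $\delta$. Let $\pi\in\Sym(G)$ have $k_1$ fixed points and $k_2$ cycles of length $2$, where $k_1+k_2\leq n^{1-\delta}$. Then Table \ref{mainTable} gives necessary and sufficient conditions for $\pi$ to be conjugate to an orthomorphism, respectively to a complete mapping. Here $s(G)=|\{g^2:g\in G\}|$.
\end{stheorem}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}\hline
$G$ & orthomorphism & complete mapping \\ \hline
elementary abelian $2$-group & $k_1=1$, $k_2=0$ & $k_1=1$, $k_2=0$ \\ \hline
any other abelian group & $k_1=1$ & $k_1\leq s(G)$, $k_2=0$ \\ \hline
nonabelian group & $k_1=1$ & $k_1\leq s(G)$ \\ \hline
\end{tabular}
\caption{The cycle types in Theorem \ref{groupTheo}}\label{mainTable}
\end{table}

\begin{stheorem}\label{oddTheo}
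There are constants $n_0$ and $\eta>0$ such that the following hold for every group $G$ of odd order $n\geq n_0$ and every $\pi\in\Sym(G)$.
\begin{enumerate}
\item $\pi$ is conjugate to an orthomorphism if and only if it has exactly one fixed point.
\item If $\pi$ moves at least $n^{1-\eta}$ points and has no $2$-cycles, then it is conjugate to a complete mapping.
\end{enumerate}
\end{stheorem}

In particular, the Friedlander--Gordon--Tannenbaum conjecture holds for large groups without the assumption of commutativity. Both parities occur in Theorem \ref{groupTheo}, so together with \cite[Corollary 1.1.4]{BW} it also answers \cite[Questions 5.3.1 and 5.3.2]{BW} affirmatively. Some bound on the number of short cycles is needed in Theorems \ref{groupTheo} and \ref{oddTheo}(2); see Subsection \ref{subsecShort}.

A cycle type is a disjoint union of directed cycles, and our proof uses little more than the fact that this graph has bounded degree. To state the general result, fix $\eps\in\{1,-1\}$ and write
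\[
x*y=x^{\eps}y\qquad(x,y\in G).
\]
An \emph{oriented graph} is a directed graph without loops that has at most one arc between any two vertices. Degrees, neighbours and distances refer to the underlying graph. If the vertices of an oriented graph $F$ are labelled by a map $\varphi$ into $G$, the arc $u\to v$ has \emph{colour} $\varphi(u)*\varphi(v)$. For $V,C\subseteq G$, we call $\varphi$ a \emph{$(V,C)$-labelling} if the labels are the elements of $V$ and the colours are the elements of $C$, each occurring once.

We write $A=G/G'$ additively, and all sums of elements of $G$ are taken in $A$. The \emph{weight} $w(v)$ of a vertex is its in-degree plus $\eps$ times its out-degree. Thus the colours of any labelling $\varphi$ add up to $\sum_vw(v)\varphi(v)$. A vertex is \emph{rare} if at most four vertices have its weight, and two distinct vertices are \emph{linked} if they have a common neighbour. Finally, $y,y'\in G$ are \emph{close} if $y=y'$ or if one of the equations $y*x=x*y'$ and $y'*x=x*y$ has more than $|G|^{7/8}$ solutions $x$.

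\begin{stheorem}\label{labelTheo}
Let $\Delta\geq1$ and $\delta>0$, and let $G$ be a group whose order $n$ is large enough in terms of $\Delta$ and $\delta$. Let $V,C\subseteq G$ each have at least $n-n^{1-\delta}$ elements, and assume that
\begin{equation}\label{identityEq}
1\notin C\quad\text{if $\eps=-1$ or $G$ is an elementary abelian $2$-group.}
\end{equation}
Let $F$ be an oriented graph with $|V|$ vertices, $|C|$ arcs and maximum degree at most $\Delta$. Suppose that some bijection $\varphi_0$ from the vertices of $F$ to $V$ has the following properties:
\begin{enumerate}[label=(\alph*)]
\item $\sum_vw(v)\varphi_0(v)=\sum C$ in $G/G'$;
\item the arcs between rare vertices have distinct colours, all in $C$;
\item linked rare vertices have labels that are not close.
\end{enumerate}
Then $F$ has a $(V,C)$-labelling.
\end{stheorem}

Conditions (a) and (b) are necessary. Condition (c) is automatic if $\eps=1$ and $G$ is abelian, or if $\eps=-1$ and $n$ is odd. Both (b) and (c) concern only boundedly many vertices, and they are void for unions of directed cycles.

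When $F$ is a matching, the theorem is a form of the random Hall--Paige theorem of \cite{MPa}. For trees, abelian groups and $\eps=1$, a criterion of this kind is due to M\"uyesser and Pokrovskiy \cite{MPb}, whose \emph{pseudoembeddings} and \emph{cores} correspond to our $\varphi_0$ and rare vertices. For general graphs of bounded degree, Ehard, Glock and Joos \cite{EGJb} obtained approximate results, in which a small proportion of the colours stays unused.

\subsection{Overview of the paper}

Section \ref{sec2} introduces a notion of quasirandomness and states Theorem \ref{techTheo}, a version of Theorem \ref{labelTheo} for sparser sets $V$ and $C$.

Section \ref{sec3} contains the main construction. We label the neighbours of some vertices of $F$ in such a way that these vertices can later take up any subset of a reservoir that has the correct size and sum. Only the neighbourhoods of single vertices are involved, which is why the global shape of $F$ does not matter. Section \ref{sec4} labels the rest of $F$, and Section \ref{sec5} derives the results on cycle types. Section \ref{sec6} gives an application to graph decompositions, two examples and some open problems.

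The strategy is the absorption method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. Absorbing sets of prescribed sum, building the absorber in a random set, and correcting by commutators are ideas from \cite{MPa,Muy}. Our network of adders has a precedent in the sorting networks of \cite{MPa} and in refined absorption \cite{DP}, and the cube in Lemma \ref{cubeLem} is a relative of the octahedra used for integral designs \cite{GJ}. Embedding in rounds by hypergraph matchings follows \cite{EGJb}.

\section{Typical sets of labels and colours}\label{sec2}

We keep $\eps$ and $\Delta$ fixed and consider a sequence of groups $G$ of orders $n\to\infty$. To prove a statement for all large $n$, it suffices to refute every sequence of counterexamples, so we may pass to subsequences. A quantity is \emph{negligible} if it is $O(n^{-\gamma})$ for some constant $\gamma>0$, and \emph{substantial} if it is at least $n^{-o(1)}$. Every sequence in $[0,1]$ has a subsequence of one of these two kinds. The letter $\nu$ denotes a negligible quantity, not necessarily the same at each occurrence. All estimates are uniform in the group elements and vertices involved.

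\begin{lemma}\label{groupLem}
\begin{enumerate}
\item If more than $3n/4$ elements of $G$ have the same square, then $G$ is an elementary abelian $2$-group.
\item Every element of $G'$ is a product of $\lceil\log_4n\rceil$ commutators.
\end{enumerate}
\end{lemma}

\begin{proof}
Both facts are known; for the second, see \cite{Gal}. In (1), let $g\in G$. More than $n/2$ elements $y$ satisfy $(gy)^2=y^2$, that is, $ygy^{-1}=g^{-1}$. They lie in one coset of the centralizer of $g$. Hence $g$ is central and $g=g^{-1}$.

For (2), let $m=\lceil\log_4n\rceil$. By Frobenius' formula, $g$ can be written as a product of $m$ commutators in $n^{2m-1}\sum_\chi\chi(g)\chi(1)^{1-2m}$ ways, where $\chi$ runs over the irreducible characters. For $g\in G'$, the linear characters contribute $|G:G'|\geq1$ to the sum. The others contribute at most $4^{-m}(n-1)<1$ in absolute value.
\end{proof}

We regard labels and colours as lying in two disjoint copies of $G$, and call both \emph{items}. A set or multiset $S$ of items has a label part $S^{\lab}$, a colour part $S^{\col}$ and a \emph{charge}
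\[
\ch(S)=\Bigl(|S^{\lab}|,\ \sum S^{\lab},\ |S^{\col}|,\ \sum S^{\col}\Bigr)\in(\IZ\times A)^2.
\]
It is \emph{pure} if one of its two parts is empty. To allow for dependencies in our random sets, we fix one of the following meanings of the word \emph{related}:
\begin{itemize}
\item[(R0)] each item is related only to itself;
\item[(R1)] (for $n$ odd and $\eps=-1$) in addition, the colours $c$ and $c^{-1}$ are related;
\item[(R2)] (for $n$ odd and $\eps=1$) in addition to (R0), the label $x$ and the colour $x^2$ are related.
\end{itemize}
In each case we have an equivalence relation with classes of size at most $2$. Theorems \ref{groupTheo} and \ref{labelTheo} need only (R0).

A colour $c$ is \emph{bad} if more than $n^{7/8}$ of the $n$ pairs $(y,x)$ with $y*x=c$ are close.

\begin{lemma}\label{collisionLem}
Let $y,y'\in G$ be distinct, and let $x\in G$ be uniformly random.
\begin{enumerate}
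\item The label $x$ is related to the colour $y*x$ with probability at most $1/n$. The same holds for the colour $x*y$.
\item The colours $y*x$ and $y'*x$ are related with probability at most $1/n$. The same holds for $x*y$ and $x*y'$.
\item The colours $y*x$ and $x*y'$ are related with probability at most $3/4$, and with probability at most $n^{-1/8}$ if $y$ and $y'$ are not close.
\end{enumerate}
Moreover, each element is close to at most $3n^{1/8}$ elements, and there are at most $3n^{1/4}$ bad colours.
\end{lemma}

\begin{proof}
The event in (1) requires (R2) and $x=y$. The colours in (2) are distinct, so they can be related only under (R1), and then only if $y^{-1}x=x^{-1}y'$. This equation is equivalent to
\begin{equation}\label{rootEq}
(y^{-1}x)^2=y^{-1}y',
\end{equation}
which has one solution when $n$ is odd.

The colours in (3) are not mutually inverse if $\eps=-1$, so they are related only if they are equal. This gives the second bound. If $\eps=1$ and they are equal for some $x$, then $y$ is not central, and the solutions form a coset of its centralizer. If $\eps=-1$, the first bound follows from \eqref{rootEq} and Lemma \ref{groupLem}(1), since $y^{-1}y'\neq1$.

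Finally, for given $y$ and $x$, each equation in the definition of closeness determines $y'$. So $y$ is close to at most $2n^{1/8}+1$ elements. There are thus at most $3n^{9/8}$ close pairs, and the last assertion follows.
\end{proof}

A \emph{pattern of size at most $K$} is a list $z_1,\ldots,z_k$ of $k\leq K$ random items with the following properties. Each $z_i$ is declared to be a label or a colour, and is uniformly distributed in $G$. It is given by a word of length at most $K$ in constants from $G$, a common set of $K$ independent uniform variables, and their inverses. An outcome is \emph{clean} if the $z_i$ are pairwise unrelated, and the pattern is \emph{generic} if it is clean with probability $1-o(1)$. Two items of a pattern are \emph{separated} if some variable occurs exactly once in one of them and not at all in the other. Separated items are independent, so they are related with probability at most $2/n$.

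A family of boundedly many disjoint pure sets is \emph{typical} if, for each fixed $K$,
\begin{equation}\label{typicalEq}
\IP(\text{clean, and }z_i\in B_i\text{ for all }i)=\IP(\text{clean})\prod_{i=1}^k\frac{|B_i|}{n}\pm\nu
\end{equation}
uniformly over all patterns $z_1,\ldots,z_k$ of size at most $K$ and all members $B_1,\ldots,B_k$ of the family. Here repetitions among the $B_i$ are allowed, and $B_i$ is of the same kind (label or colour) as $z_i$.

\begin{lemma}\label{typicalLem}
\begin{enumerate}
\item The set of all labels and the set of all colours form a typical family. A typical family stays typical if its members are changed in $\nu n$ items and remain pure and disjoint.
\item Distribute the items of each member $B$ of a typical family at random among boundedly many sets $B^{(l)}$. Suppose that each item of $B$ goes to $B^{(l)}$ with probability $p_{B,l}$, and that different classes of related items are treated independently. Then with probability $1-o(1)$, the new family is typical and $|B^{(l)}|=p_{B,l}|B|\pm\nu n$. In particular, the members of a typical family can be split into boundedly many parts of any prescribed sizes so that the family stays typical.
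\item Consider a pattern of size at most $K$ that is clean with probability $\Omega(1)$. Let $B_1,\ldots,B_k$ be as in \eqref{typicalEq}, with $|B_i|\geq\rho n$ and $\rho$ substantial. Let $Y$ be a set of $o(\rho^Kn)$ items, and $E$ an event of negligible probability. Then with probability $\Omega(\rho^K)$, the outcome is clean, $z_i\in B_i\setminus Y$ for all $i$, and $E$ fails.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (3) follow from the definition, because a pattern meets a given set $Y$ with probability at most $K|Y|/n$.

For (2), view the left side of \eqref{typicalEq} for the new family as a function of the random distribution. The items of a clean outcome lie in different classes. So the expectation is the corresponding quantity for the old family, multiplied by the relevant $p_{B,l}$. Changing the choice for one class changes the value by at most $2K/n$. By the bounded differences inequality \cite{McD}, a deviation above $n^{-1/3}$ has probability at most $2\exp(-n^{1/3}/(4K^2))$. There are only $\exp(O(\log^3n))$ choices of a pattern of size at most $\log n$ and of the sets, so a union bound applies. Patterns with one item give the sizes. Exact sizes are then obtained using (1).
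\end{proof}

By Lemma \ref{typicalLem}(1), the following result contains Theorem \ref{labelTheo}. It is proved in Sections \ref{sec3} and \ref{sec4}.

\begin{theorem}\label{techTheo}
Let $V$ be a set of labels and $C$ a set of colours such that $\{V,C\}$ is typical, $|V|/n$ and $|C|/n$ are substantial, and \eqref{identityEq} holds. Let $F$ be an oriented graph with $|V|$ vertices, $|C|$ arcs and maximum degree at most $\Delta$. Suppose that a bijection $\varphi_0$ from its vertices to $V$ satisfies conditions (a)--(c) of Theorem \ref{labelTheo}. Then $F$ has a $(V,C)$-labelling for all large $n$.
\end{theorem}

\section{Switches and absorbers}\label{sec3}

In this section, we are given a supply of \emph{sites} in $F$. These are vertices at pairwise distance at least $5$ which all have the same in-degree $a\geq1$ and the same degree $d$, and hence the same weight. To \emph{prepare} a site is to label its $d$ neighbours. This \emph{uses} $d$ labels and the colours of any arcs between those neighbours. The \emph{star at $x$} of a prepared site consists of the label $x$ and the $d$ colours that arise when the site is labelled $x$. A collection of prepared sites \emph{covers} a set $T$ if $T$ is a disjoint union of stars, one for each site, with no item repeated within a star.

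Fix a set $R$ of items without bad colours such that $\{R^{\lab},R^{\col}\}$ is typical and both parts have size at least $\rho n$, where $\rho$ is substantial. Our constructions consist of \emph{draws}. In a draw, we sample a generic pattern of size at most $K=K(\Delta)$, conditioned on the outcome being clean and consisting of items of $R$ that have not been drawn before. We call these items \emph{fresh}.

A draw may also prepare boundedly many new sites. In that case, the items used will be among those of the pattern, and any two neighbours of the same site will have independent labels before conditioning. We then condition also on no two such labels being close. By Lemmas \ref{collisionLem} and \ref{typicalLem}(3), the event on which we condition has probability $\Omega(\rho^K)$ as long as the number of draws is $o(\rho^Kn)$.

For example, $s-2$ draws give a fresh pure set of any size $s\geq3$ and any prescribed sum: draw $s-3$ single items and a triple $x,y,(xy)^{-1}g$ with a suitable constant $g$. Also, for boundedly many distinct constants $g_i$, the colours $xg_i$ form a generic pattern by Lemma \ref{collisionLem}(2).

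An item is \emph{old} if it is not a bad colour and either lies outside $R$ or has already been drawn. A \emph{selector} for sets $T_1,\ldots,T_k$ of old items is a collection of prepared sites that covers $T_i\cup W$ for each $i$. Here $W$, the \emph{interior}, is a fixed set of items that were drawn, but not used, in constructing the selector. A \emph{switch} is a selector for two sets.

\begin{lemma}\label{cubeLem}
If $c,ch,c',c'h$ are distinct old colours, then one draw yields a switch for $\{c,c'h\}$ and $\{ch,c'\}$.
\end{lemma}

\begin{proof}
Take sites $v_\omega$ indexed by the vertices $\omega=(\omega_0,\ldots,\omega_d)$ of the cube $\{0,1\}^{d+1}$. Number the neighbours of each site $1,\ldots,d$, with the in-neighbours first. We use the following independent variables.
\begin{itemize}
\item If $\eps=1$, there is one variable $s_\omega$ for each value of $(\omega_1,\ldots,\omega_a)$, and one variable $t_\omega$ for each nonzero value of $(\omega_{a+1},\ldots,\omega_d)$. If the latter tuple is zero or empty, put $t_\omega=1$.
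\item If $\eps=-1$, there is one variable $s_\omega$ for each value of $(\omega_1,\ldots,\omega_d)$, and $t_\omega=1$.
\item There is one variable $\alpha$ for each edge of the cube in a direction $j\geq1$, except for the \emph{special edge} from $\mathbf0$ to $\mathbf e=(0,1,0,\ldots,0)$. On that edge, $\alpha$ stands for $c$ at $\mathbf0$ and for $c'$ at $\mathbf e$.
\end{itemize}
The site $v_\omega$ has two candidate labels $x_{\omega,\sigma}=s_\omega h^\sigma t_\omega$, where $\sigma\in\{0,1\}$. Its $j$-th neighbour gets the label $y_{\omega,j}$ in the following table, where $\alpha$ belongs to the edge at $\omega$ in direction $j$. The last column is the colour of the arc between this neighbour and $v_\omega$ when $v_\omega$ is labelled $x_{\omega,\sigma}$.
\[
\begin{array}{|l|c|c|}\hline
 & y_{\omega,j} & \text{colour}\\ \hline
j\leq a & (\alpha s_\omega^{-1})^{\eps} & \alpha h^\sigma t_\omega\\
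j>a,\ \eps=1 & t_\omega^{-1}\alpha & s_\omega h^\sigma\alpha\\
j>a,\ \eps=-1 & s_\omega\alpha & h^{-\sigma}\alpha\\ \hline
\end{array}
\]
The two ends of an edge in direction $0$ have the same candidate labels. For each $\sigma$, the two ends of a nonspecial edge in direction $j\geq1$ have the same colour on their $j$-th arcs. Our pattern consists of
\begin{enumerate}[label=(\roman*)]
\item the two candidate labels for each edge in direction $0$;
\item the two colours for each nonspecial edge in another direction;
\item the labels $y_{\omega,j}$;
\item the colours of the arcs between neighbours of the same site.
\end{enumerate}
Let $W$ consist of the items (i) and (ii). For $\tau\in\{0,1\}$, label $v_\omega$ by $x_{\omega,\sigma}$ with $\sigma\equiv\tau+\omega_0+\cdots+\omega_d\pmod2$. The two ends of each edge have different values of $\sigma$, so each item of $W$ is covered once. The special edge contributes $\{c,c'h\}$ if $\tau=0$, and $\{ch,c'\}$ if $\tau=1$.

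Each listed item contains some variable exactly once, so it is uniform. Labels of different neighbours of a site are separated. It remains to show that the pattern is generic. For $\omega\in\{\mathbf0,\mathbf e\}$, the pair $(y_{\omega,1},x_{\omega,\sigma})$ is uniform among the pairs of one of the four given colours. These colours are not bad, so with probability $1-o(1)$,
\begin{equation}\label{specialEq}
y_{\omega,1}\text{ is not close to }x_{\omega,0}\text{ or }x_{\omega,1}\qquad(\omega\in\{\mathbf0,\mathbf e\}).
\end{equation}
No variable $\alpha$ occurs twice in an item, so items involving different sets of these variables are separated. An item involving two of them is determined by those two. This leaves two cases.

\emph{Items involving no variable $\alpha$.} These are the labels (i) and the labels $y_{\mathbf0,1}$, $y_{\mathbf e,1}$. Two of them are separated if they have different tuples $(\omega_1,\ldots,\omega_d)$. Otherwise they are distinct, by $h\neq1$ or by \eqref{specialEq}.

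\emph{Items involving only the variable $\alpha$ of an edge $\{\omega,\omega'\}$ in direction $j$.} These include $y=y_{\omega,j}$, $y'=y_{\omega',j}$ and two colours (ii). The labels $y$ and $y'$ are separated by a variable $s$ or $t$. Given all variables $s$ and $t$, each of $y,y'$ is uniform. So by Lemma \ref{collisionLem}(1,2), with probability $1-o(1)$ the two colours are unrelated to each other and to $y,y'$.

There is at most one further item in this case. It occurs if one end of the edge, say $\omega$, is $\mathbf0$ or $\mathbf e$, and it is the colour of an arc between the vertices labelled $y_{\omega,1}$ and $y$. It involves only $\alpha$ and $s_\omega$, so $s_{\omega'}$ or $t_{\omega'}$ separates it from $y'$. By Lemma \ref{collisionLem} and \eqref{specialEq}, with probability $1-o(1)$ it is unrelated to $y$ and to the two colours (ii).
\end{proof}

We need one more way of preparing a site. Given distinct old labels $x_1,\ldots,x_k$ with $k\leq8$, label the neighbours of a site by independent variables. Form the pattern consisting of the items used and the $kd$ colours in the stars at $x_1,\ldots,x_k$. Two of these items are separated unless both involve the same single variable, and then Lemma \ref{collisionLem}(1,2) applies. So one draw makes all these items fresh. We say that the site is \emph{prepared for} $x_1,\ldots,x_k$.

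If the sites have weight $w$, the colours in the star at $x$ add up to $wx$ plus a constant depending on the site. Therefore:
\begin{equation}\label{starEq}
\text{the charge of a set covered by given sites is determined by the sum of its labels.}
\end{equation}

\begin{lemma}\label{switchLem}
For disjoint sets $T,T'$ of old items with $\ch(T)=\ch(T')$, a switch can be constructed in $O(|T|+\log n)$ draws.
\end{lemma}

\begin{proof}
We may treat labels and colours separately. First let $T=\{c_1,\ldots,c_s\}$ and $T'=\{c_1h_1,\ldots,c_sh_s\}$ consist of colours. Then $h_1\cdots h_s\in G'$. By Lemma \ref{groupLem}(2), its inverse is a product of $O(\log n)$ nontrivial commutators. For each of these, $g^{-1}h^{-1}gh$, in turn, draw fresh colours $z,zg,z',z'h$ and extend the list of pairs $(c_i,h_i)$ by
\[
(zg,g^{-1}),\quad(z'h,h^{-1}),\quad(z,g),\quad(z',h).
\]
This adds the same four colours to $\{c_i\}$ and to $\{c_ih_i\}$, and they will belong to the interior. Now all $h_i$ are nontrivial and their product is $1$.

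Cut the list wherever the partial product is $1$. It suffices to treat each segment, so assume that the products $g_i=h_1\cdots h_i$ satisfy $g_0=g_k=1$ and $g_i\neq1$ for $0<i<k$. For $1\leq i\leq k$, draw a fresh set of colours $W_i=\{t_i,t_ig_{i-1},t_ig_i\}$. It has two elements if $i\in\{1,k\}$, and three otherwise. Lemma \ref{cubeLem} gives switches for
\begin{align*}
&\{c_i,\ t_ig_i\}\quad\text{and}\quad\{c_ih_i,\ t_ig_{i-1}\}&&(1\leq i\leq k),\\
&\{t_i,\ t_{i+1}g_i\}\quad\text{and}\quad\{t_ig_i,\ t_{i+1}\}&&(1\leq i<k).
\end{align*}
The sets on the left partition $\{c_1,\ldots,c_k\}\cup\bigcup_iW_i$, and those on the right partition $\{c_1h_1,\ldots,c_kh_k\}\cup\bigcup_iW_i$. Together they form the required switch.

Now let $T=\{x_1,\ldots,x_s\}$ and $T'=\{x'_1,\ldots,x'_s\}$ consist of labels. For each $i$, prepare a site for $x_i,x'_i$. These sites cover $T\cup D$ and $T'\cup D'$, where $D,D'$ are disjoint sets of fresh colours. By \eqref{starEq}, $\ch(D)=\ch(D')$. Adding a switch for $D'$ and $D$ gives a switch for $T$ and $T'$ whose interior contains $D\cup D'$.
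\end{proof}

\begin{lemma}\label{selectorLem}
Let $T_1,\ldots,T_k$, with $k\leq8$, be sets of old items of equal charge, not necessarily disjoint. A selector for them can be constructed in $O(|T_1|+\log n)$ draws.
\end{lemma}

\begin{proof}
Put $s=|T_1|+3$. For each $i\leq k$, draw fresh labels $x_{i,1},\ldots,x_{i,s}$ with sum $0$. Prepare $s$ sites, the $l$-th of them for $x_{1,l},\ldots,x_{k,l}$, and let $Q_i$ be the union of their respective stars at $x_{i,1},\ldots,x_{i,s}$. The sets $Q_i$ are disjoint, and they have equal charge by \eqref{starEq}. Each has at least $s$ labels and $s$ colours. We can therefore draw fresh sets $N_i$ of charge $\ch(Q_i)-\ch(T_i)$. By Lemma \ref{switchLem}, construct switches $S_i$ for $Q_i$ and $T_i\cup N_i$ ($i\leq k$), and switches $S'_i$ for $N_i$ and $N_{i+1}$ ($i<k$).

To select $T_i$, let the $s$ sites cover $Q_i$. Let $S_i$ select $T_i\cup N_i$, and let $S_j$ select $Q_j$ for $j\neq i$. Let $S'_j$ select $N_j$ for $j<i$, and $N_{j+1}$ for $j\geq i$. Besides $T_i$, this covers each $Q_j$, each $N_j$ and the interior of each switch exactly once.
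\end{proof}

\begin{proposition}\label{absorberProp}
Let $X$ be a set of at least $\sqrt n$ items that is disjoint from $R$ and contains no bad colours, and let $L_0\subseteq X$. In $O(|X|\log^2n)$ draws, one can construct a selector for the family of all $L\subseteq X$ with $\ch(L)=\ch(L_0)$.
\end{proposition}

\begin{proof}
We build a network that computes $\ch(L)$ in binary. A \emph{bit} is a pair $P=(P^0,P^1)$ of disjoint sets of items, and its \emph{value} is $\val(P)=\ch(P^1)-\ch(P^0)$. A \emph{gate} has input bits $P_1,\ldots,P_k$ with $k\leq3$, freshly drawn output bits $Q_1,\ldots,Q_l$, and a function $f:\{0,1\}^k\to\{0,1\}^l$ such that
\[
\sum_i\sigma_i\val(P_i)=\sum_jf_j(\sigma)\val(Q_j)\qquad\text{for all }\sigma\in\{0,1\}^k.
\]
The $2^k$ sets $\bigcup_iP_i^{\sigma_i}\cup\bigcup_jQ_j^{1-f_j(\sigma)}$ then have equal charge. We realize the gate by a selector for them, using Lemma \ref{selectorLem}.

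We will start from certain \emph{source} bits and add gates one at a time. Each source is an input of exactly one gate. Each output is an input of at most one later gate, and is called \emph{terminal} if there is none. Assigning states in $\{0,1\}$ to the sources determines the states of all bits through the functions $f$. With the corresponding selections, the gates together cover their interiors and
\begin{itemize}
\item $P^\sigma$ for each source $P$ in state $\sigma$,
\item $P^0\cup P^1$ for each nonterminal output $P$,
\item $P^{1-\sigma}$ for each terminal bit $P$ in state $\sigma$.
\end{itemize}
It thus suffices to arrange that the sources contribute $L$, while the states of the terminal bits do not depend on $L$.

Decompose both copies of $A$ into nontrivial cyclic groups, and write
\[
(\IZ\times A)^2=\IZ e_1\oplus\IZ e_2\oplus\bigoplus_{i=3}^r(\IZ/m_i\IZ)e_i,
\]
where $e_1,e_2$ count labels and colours. For an item $x$, write $\ch(\{x\})=\sum_ib_i(x)e_i$ with $b_1(x),b_2(x)\in\{0,1\}$ and $0\leq b_i(x)<m_i$ for $i\geq3$. These integers have $O(\log n)$ binary digits in total. Each output bit will be given a \emph{type} $(i,j)$ and have value $2^je_i$. Such a bit can be drawn with $O(1)$ items if $i\geq3$, and with $O(2^j)$ items if $i\leq2$. The gates are as follows.
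\begin{enumerate}
\item For each $x\in X$, there is a source $(\emptyset,\{x\})$. A gate copies its state to one output of type $(i,j)$ for each $i$ and each power $2^j$ in the binary expansion of $b_i(x)$.
\item For each $i\geq3$ and $0\leq l\leq\log_2n$, there is a source $(\emptyset,\emptyset)$. A gate copies its state to one output of type $(i,j)$ for each power $2^j$ in the binary expansion of $2^lm_i$. This is allowed because $m_ie_i=0$.
\item For each $i$, and for $j=0,1,2,\ldots$ in turn, repeat the following while at least two bits of type $(i,j)$ are terminal. Feed three of them, or two if only two remain, into a gate that adds their states in binary. It has one output of type $(i,j)$ and one of type $(i,j+1)$.
\end{enumerate}
If stage $(i,j)$ of (3) starts with $N$ terminal bits of type $(i,j)$, it creates at most $N/2$ gates, and as many bits of type $(i,j+1)$. So the process ends, and the number of gates in (3) is at most the number of outputs in (1) and (2), which is $O(|X|\log n)$. For $i\leq2$, stage $(i,j)$ has at most $|X|/2^j$ gates. Hence $O(|X|\log^2n)$ draws suffice.

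Given $L$, put the source $(\emptyset,\{x\})$ in state $1$ exactly when $x\in L$. The gates in (3) preserve, for each $i$, the integer $\sum2^j\sigma$ taken over the terminal bits of types $(i,j)$ with states $\sigma$. At the end there is at most one terminal bit of each type. Their states are therefore the binary digits of this integer. For $i\leq2$, the integer is $|L^{\lab}|$ or $|L^{\col}|$, which does not depend on $L$. For $i\geq3$, it equals
\[
\sum_{x\in L}b_i(x)+k_im_i,
\]
where the sources in (2) let us choose $k_i\in\{0,\ldots,n\}$ freely. The sum over $L$ lies in $[0,nm_i)$, and its least nonnegative residue $r_i$ modulo $m_i$ is determined by $\ch(L_0)$. So we can make the integer equal to $r_i+nm_i$ for every $L$.
\end{proof}

\section{Labelling graphs of bounded degree}\label{sec4}

We need the following case of a theorem of Ehard, Glock and Joos, obtained by taking $\delta=1/4$ and indicator functions as weights in \cite[Theorem 1.2]{EGJa}.

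\begin{theorem}\label{egjTheo}
Let $r\geq2$ and $\gamma=1/(200r^2)$, and let $D$ be large in terms of $r$. Let $H$ be an $r$-uniform hypergraph with at most $\exp(D^{\gamma^2})$ edges, in which each vertex lies in at most $D$ edges and each pair of vertices in at most $D^{3/4}$. Let $\mathcal E$ be a family of at most $\exp(D^{\gamma^2})$ sets of edges, each of size at least $D^{5/4}$. Then $H$ has a matching $M$ with $|M\cap E|=(1\pm D^{-\gamma})|E|/D$ for all $E\in\mathcal E$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{techTheo}]
Let $K=K(\Delta)\geq3$ bound the sizes of all patterns in Section \ref{sec3} and below. Put
\[
\rho_0=\min\{|V|,|C|\}/n,\qquad\rho_{i+1}=(\rho_i/\log n)^K\quad(0\leq i\leq3).
\]
These numbers are substantial, and $\rho_{i+1}\log^2n=o(\rho_i^K)$. We extend a partial labelling $\varphi$ step by step. The items it uses will always be distinct elements of $V\cup C$. Until the last step, we also maintain the following condition.
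\begin{itemize}
\item[(I)] Labelled vertices with a common unlabelled neighbour do not have close labels.
\end{itemize}

Begin by labelling the rare vertices as in $\varphi_0$, which is permitted by (b) and (c). For each weight of a vertex that is not rare, choose five vertices of that weight, called \emph{adjusters}. At least $|C|/\Delta$ vertices have positive in-degree. So we can choose $\Omega(\rho_0n)$ sites as in Section \ref{sec3}, all at distance at least $5$ from the rare vertices and the adjusters. Fix an in-neighbour $v^-$ of each site $v$. Set aside $\lceil\rho_4n\rceil$ \emph{spare} sites. Call a vertex \emph{reserved} if it is an adjuster or is within distance $3$ of a spare site.

Steps 1--3 need $O(\rho_1n)$ sites, which we take from those that are not spare. These steps only label vertices within distance $1$ of such sites. Vertices belonging to different sites in this way are neither adjacent nor linked, and none is reserved.

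\medskip\noindent\emph{Step 1: Bad colours.}
For each unused bad colour $t\in C$, take a new site $v$. Label $v$ by a variable $x$ and $v^-$ by $(tx^{-1})^\eps$, so that the arc $v^-\to v$ has colour $t$. Label their common neighbours by further independent variables. Consider the pattern of all new items other than $t$.

The labels of $v$ and $v^-$ coincide only if $x*x=t$. By \eqref{identityEq} and Lemma \ref{groupLem}(1), they differ with probability at least $1/4$. Given distinct values for them, Lemma \ref{collisionLem} shows that the two arcs joining a common neighbour to $v$ and $v^-$ have unrelated colours with probability at least $1/4$. These events are independent for different common neighbours. All other pairs of items are separated. So the pattern is clean with probability at least $4^{-\Delta}-o(1)$.

By Lemma \ref{typicalLem}(3), we can choose its items to be distinct unused elements of $V\cup C$, none a bad colour, with no two labels close except possibly those of $v$ and $v^-$. These two vertices have no unlabelled common neighbour, so (I) holds. Altogether, this step labels $O(n^{1/4})$ vertices.

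\medskip\noindent\emph{Step 2: The absorber.}
By Lemma \ref{typicalLem}, we can split the unused items of $V\cup C$ into sets $R',R,X,B$ whose label and colour parts form a typical family, where
\[
|R'|=|(R')^{\lab}|=\lceil\rho_1n\rceil,\quad|R^{\lab}|=|R^{\col}|=\lceil\rho_2n\rceil,\quad|X^{\lab}|=|X^{\col}|=\lceil\rho_3n\rceil.
\]
Choose $L_0\subseteq X$ so that $X\setminus L_0$ has as many labels as there are reserved vertices, and as many colours as there are arcs with a reserved end. Apply Proposition \ref{absorberProp}, which needs $o(\rho_2^Kn)$ draws. We call the resulting selector the \emph{absorber} and denote its interior by $W$. Its sites stay unlabelled for now.

\medskip\noindent\emph{Step 3: Using up $R$ and $R'$.}
For each unused colour $t\in R\setminus W$, take a new site $v$. Label $(v^-,v)$ by a uniformly random pair of colour $t$, conditioned on its entries being unused elements of $R'$ that are not close. As $t$ is not bad, this event has probability $\Omega(\rho_1^K)$ by Lemma \ref{typicalLem}(3). Then put each unused label of $(R\cup R')\setminus W$ on a new site. The unused items of $V\cup C$ are now exactly those of $W\cup X\cup B$.

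A \emph{curve} is a set of the form
\[
\{(y,y'):y*x=c\text{ and }y'*x=c'\text{ for some }x\in G\},
\]
with $c,c'\in G$, where either or both of the products may be reversed. There are at most $4n^2$ curves. Each is the graph of a permutation of $G$, and its transpose is again a curve. The \emph{load} of a curve $\Gamma$ is the number of linked pairs $(u,u')$ of labelled vertices with $(\varphi(u),\varphi(u'))\in\Gamma$. We claim that the following holds with probability $1-o(1)$.
\begin{itemize}
\item[(II)] Every curve has load $O(n^{1/4})$.
\end{itemize}
It holds after Step 1. Each draw in Step 2, and each choice of a pair in Step 3, adds $O(1)$ to the load of $\Gamma$. Given the earlier choices, a draw adds something with probability $O(\rho_2^{-K}/n)$, since labels of neighbours of a site are pairwise independent before conditioning. For the colour $t$ in Step 3, the probability is $O(\rho_1^{-K}m_t/n)$, where $m_t$ counts the pairs of colour $t$ in $\Gamma$. Since $\sum_tm_t=n$, these bounds add up to some $\lambda\leq n^{o(1)}$ in each of the two steps. The probability that $k$ or more choices in one step contribute is at most $\lambda^k/k!$. Taking $k=\lceil n^{1/4}\rceil$ and summing over the curves proves the claim. Fix choices for which (II) holds.

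\medskip\noindent\emph{Step 4: Most of the graph.}
Let $U$ be the set of unlabelled vertices that are neither reserved nor sites of the absorber. The absorber covers $W\cup L_0$, so the choice of $L_0$ gives $|U|=|B^{\lab}|$. Likewise, $|B^{\col}|$ is the number of uncoloured arcs that have no reserved end and are not incident with a site of the absorber.

Partition $U$ into at most $\Delta^2+1$ sets within which all distances are at least $3$, and order these sets. The \emph{back neighbours} of $v\in U$ are its neighbours that are already labelled or lie in an earlier set. Refine the partition, respecting the order, to sets $U_1,\ldots,U_m$ with $m=O(1)$, such that all vertices of $U_k$ have the same number $d_k$ of back neighbours. Then $\sum_kd_k|U_k|=|B^{\col}|$. We can thus split $B^{\lab}$ into sets $B_{k,0}$ and $B^{\col}$ into sets $B_{k,1},\ldots,B_{k,d_k}$, with $|B_{k,j}|=|U_k|$, which form a typical family. Pass to a subsequence along which $m$ and the $d_k$ are constant and each $|U_k|/n$ is negligible or substantial.

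In round $k=1,\ldots,m$, we label all but $\nu n$ vertices of $U_k$, using only items of the sets $B_{k,j}$ and preserving (I) and (II). If $p=|U_k|/n$ is negligible, we do nothing. Otherwise, write $d=d_k$ and $B_j=B_{k,j}$ for the rest of this step. Let $U'$ consist of the vertices of $U_k$ all of whose back neighbours are labelled. By induction, $|U'|\geq pn-\nu n$. The vertices of $U'$ have no other labelled neighbours.

For $v\in U'$ and $x\in G$, form the tuple
\[
e(v,x)=(v,z_0,z_1,\ldots,z_d),
\]
where $z_0$ is the label $x$, and $z_j$ is the resulting colour of the arc between $v$ and its $j$-th back neighbour. For fixed $v$, each $z_j$ is a bijective function of $x$. Any two distinct objects lie together in $O(n^{1/4})$ tuples. Indeed, a vertex and an item lie in $O(1)$ tuples. So do a label and a colour, since they leave two possibilities for the label of a back neighbour. For two colours, the bound follows from (II).

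Let $H$ be the $(d+2)$-uniform hypergraph whose edges are the tuples with pairwise unrelated items $z_j\in B_j$. Put $D=p^{d+1}n$. By (I) and Lemma \ref{collisionLem}, the items of $e(v,x)$ are pairwise unrelated for all but $\nu n$ values of $x$. By typicality, each $v\in U'$ therefore has degree $D\pm\nu n$, and $H$ has $pnD\pm\nu n^2$ edges.

Fix $j$. The sum $\sum_{z\in B_j}\deg(z)^2$ counts the triples $(v,v',z)$ such that the tuples through $v$ and $v'$ with $z_j=z$ are both edges. For fixed $v,v'$, the item $z$ and the other $2d$ items form a pattern in the variable $z$. Its clean outcomes contribute at most $(p^{2d+1}+\nu)n$. If both tuples are edges but the outcome is not clean, then an item $z'\neq z$ of the second is related to an item of the first. Given $v$ and $z$, this leaves $O(1)$ choices of $z'$, and so $O(n^{1/4})$ choices of $v'$. Hence
\[
\sum_{z\in B_j}\deg(z)^2\leq pnD^2+\nu n^3,\qquad\text{and thus}\qquad\sum_{z\in B_j}(\deg(z)-D)^2\leq\nu n^3.
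\]
Choose a negligible $\xi>0$ such that the last sum is at most $\xi^3n^3$ for all $j$, and all degrees in $U'$ are at most $D'=D+\xi n$. At most $\xi n$ items of each $B_j$ have degree above $D'$, and all degrees are at most $n$. Delete the edges containing these items. Also delete $e(v,x)$ whenever $x$ is close to the label of a vertex linked to $v$. We lose only $\nu n^2$ edges.

Apply Theorem \ref{egjTheo} with $D'=n^{1-o(1)}$ in place of $D$. Let $\mathcal E$ contain the set of all remaining edges and one further set for each curve $\Gamma$, chosen as follows. There are $O(n)$ edges $e(v,x)$ with $(x,\varphi(u))\in\Gamma$ for some labelled vertex $u$ linked to $v$. Enlarge this set arbitrarily to $\lceil(D')^{5/4}\rceil$ edges. We obtain a matching with at least $pn-\nu n$ edges, of which $O(n^{1/4})$ lie in each enlarged set. Put $\varphi(v)=x$ for each edge $e(v,x)$ of the matching. No two vertices of $U'$ are adjacent or linked, so no item is repeated, and (I) and (II) persist. This completes the round.

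\medskip\noindent\emph{Step 5: The leftover.}
Only $\nu n$ items of $B$ are still unused. Use them up as in Step 3, now at spare sites and with $X^{\lab}$ in place of $R'$. The vertices labelled at one spare site are neither adjacent nor linked to any other labelled vertex, so (I) persists. We no longer need (II).

Apart from the adjusters and the sites of the absorber, $O(\rho_4n)$ vertices are unlabelled. Treat them one at a time. A variable label and the resulting colours form a generic pattern, by (I) and Lemma \ref{collisionLem}. By Lemma \ref{typicalLem}(3), we can choose these items to be distinct unused elements of $X$, with the new label not close to that of any linked vertex.

\medskip\noindent\emph{Step 6: Adjusting and absorbing.}
Provisionally label the sites of the absorber so that they cover $W\cup L_0$. We label the adjusters so that the resulting map $\psi$, defined on all vertices, satisfies
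\begin{equation}\label{classEq}
\sum_{w(v)=k}\psi(v)=\sum_{w(v)=k}\varphi_0(v)\qquad\text{for every integer }k.
\end{equation}
This already holds for the weights of rare vertices. For each other weight that occurs, label its adjusters by $x_1,x_2,x_3,x_4,(x_1x_2x_3x_4)^{-1}g$, with new variables $x_i$ and a suitable constant $g$. The labels of any four adjusters are independent and uniform.

Each new item depends on one or two adjusters. Two items that depend on different sets of adjusters are related with probability at most $2/n$. If two items depend on the same set, that set is a single adjuster, and (I) and Lemma \ref{collisionLem} apply. So the new items form a generic pattern, and we can choose them to be distinct unused elements of $X$, disregarding the provisional labels.

Let $L$ be the set of items of $X$ that are still unused in this sense. The labels and colours of $\psi$ form the multiset obtained from $V\cup C$ by removing $L$ and adding $L_0$. It has $|V|$ labels and $|C|$ colours. By \eqref{classEq} and (a), their sums are $\sum V$ and $\sum C$. Hence $\ch(L)=\ch(L_0)$. Relabel the sites of the absorber so that they cover $W\cup L$. The result is a $(V,C)$-labelling of $F$.
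\end{proof}

\section{Cycle types}\label{sec5}

A permutation $f$ of $G$ is a complete mapping ($\eps=1$), respectively an orthomorphism ($\eps=-1$), exactly when the arcs $x\to f(x)$ have distinct colours. A union of directed cycles of lengths at least $3$ is an oriented graph in which every vertex has weight $1+\eps$. For such a graph with at least five vertices, conditions (a)--(c) reduce to
\begin{equation}\label{cycleEq}
\sum C=(1+\eps)\sum V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{groupTheo}]
The conditions in Table \ref{mainTable} are necessary, whatever the size of $k_1+k_2$. The fixed points of an orthomorphism correspond to its arcs of colour $1$, so there is exactly one. The fixed points of a complete mapping have distinct squares, and a $2$-cycle $(x,y)$ of it requires $xy\neq yx$. In an elementary abelian $2$-group, the two notions coincide.

For sufficiency, we first place the short cycles. If $\eps=-1$, take $1$ as the fixed point. If moreover $k_2>0$, then at least $n/4$ elements $c$ satisfy $c\neq c^{-1}$, by Lemma \ref{groupLem}(1). So we can greedily choose disjoint $2$-cycles $(x,xc)$ with distinct colours. If $\eps=1$, choose $k_1$ fixed points with distinct squares. If moreover $k_2>0$, then $G$ is nonabelian, and at least $n^2/4$ pairs $(x,y)$ do not commute. At any time, only $o(n^2)$ pairs have a used label among $x,y$ or a used colour among $xy,yx$. So again we can choose the $2$-cycles greedily.

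Let $V$ and $C$ be the sets of unused labels and colours. They have equal size $n-O(n^{1-\delta})$, and \eqref{identityEq} holds. The used colours add up to $1+\eps$ times the sum of the used labels, and $\sum G=0$ by the Hall--Paige condition. This gives \eqref{cycleEq}, and Theorem \ref{labelTheo}, with $\delta/2$ in place of $\delta$, provides the remaining cycles.
\end{proof}

The $2$-cycles of an orthomorphism use a set of colours that is closed under inversion, so the same must be true of the other cycles. The next lemma arranges this when those cycles contain few points.

\begin{lemma}\label{symmetricLem}
Let $n$ be odd and $\eps=-1$. Given integers $\ell_1,\ldots,\ell_r\geq3$ whose sum is even and $o(n)$, there are, for large $n$, disjoint cycles in $G$ of these lengths whose colours are distinct and form a set closed under inversion.
\end{lemma}

\begin{proof}
Pair up the odd lengths. We treat each even length and each such pair in turn, keeping the set of used colours closed under inversion. At all times, $o(n)$ items are in use.

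We first find commuting elements $g,h$ such that $g^{\pm1},h^{\pm1}$ are four distinct unused colours. If at least $n/10$ elements have order above $3$, take a suitable such $g$ and $h=g^2$; this is possible since squaring is bijective. Otherwise, choose $g,z$ at random. With probability at least $3/5-o(1)$, we have $g^3=z^3=(gz)^3=(gz^{-1})^3=1$ and $z\neq g^{\pm1}$, and $g,z,zgz^{-1}$ are nontrivial and unused. The relations give
\[
g\cdot zgz^{-1}=z^{-1}g^{-1}z=zgz^{-1}\cdot g.
\]
Take $h=z$ if $z$ commutes with $g$, and $h=zgz^{-1}$ otherwise. In the latter case $h\neq g^{-1}$, since $n$ is odd.

For an even length, start with the cycle $(1,g,gh,h)$, which has colours $g,h,g^{-1},h^{-1}$. For two equal odd lengths, start with $(1,g,y)$ and $(1,y,g)$. For two different odd lengths, start with $(1,g,y)$ and $(1,y,g,gh,h)$. In each case the colours form a set closed under inversion. Since square roots are unique, for all but $o(n)$ choices of $y$ these colours are distinct and unused, and each cycle has distinct vertices. Left translation preserves colours, so we can move the cycles to disjoint sets of unused labels.

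Two arcs $x\to xc$ and $x'c\to x'$ with inverse colours can be replaced by the paths
\[
x\to xz\to xc\qquad\text{and}\qquad x'c\to x'z\to x'.
\]
The new colours are $z^{\pm1}$ and $(z^{-1}c)^{\pm1}$. We have $x\neq x'$, as there are no $2$-cycles. So for all but $o(n)$ choices of $z$, the new items are distinct and unused. The two paths again contain arcs with inverse colours, so the operation can be repeated. From the $4$-cycle we get every even length, and from the two triangles every pair of equal lengths. In the third configuration, we can operate across the two cycles and also within the pentagon. This gives the lengths $3+i$ and $5+i+2j$ for all $i,j\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oddTheo}]
If (2) fails for all $n_0$ and $\eta$, there is a sequence of counterexamples in which $\pi$ moves $m$ points and $m/n$ is substantial. Use the relation (R2). Select each class, consisting of a label $x$ and the colour $x^2$, with probability $m/n$, and then alter $\nu n$ decisions so that exactly $m$ classes are selected. By Lemma \ref{typicalLem}, this yields a typical family $\{V,C\}$ with $|V|=m$ and $C=\{x^2:x\in V\}$. Equation \eqref{cycleEq} holds, so Theorem \ref{techTheo} realizes the nontrivial cycles of $\pi$ on $V$ with colour set $C$. Fixing all other points gives a complete mapping, a contradiction.

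For (1), consider a sequence of permutations $\pi$ with one fixed point, $k$ cycles of length $2$, and $m=n-1-2k$ points on longer cycles. By Theorem \ref{groupTheo}, we may assume that $k/n$ is substantial. Use the relation (R1). We will place the fixed point and the longer cycles so that the following holds: the $2k$ unused labels form a set $V_2$, the unused colours form a disjoint union $C_2\cup C_2^{-1}$, and $\{V_2,C_2\}$ is typical.

If $m/n$ is negligible, apply Lemma \ref{symmetricLem}, choose any unused label as the fixed point, and form $C_2$ by choosing a random element of each unused pair $\{c,c^{-1}\}$. Typicality follows from Lemma \ref{typicalLem}.

If $m/n$ is substantial, let $1$ be the fixed point. Put each other label into $V_1$ with probability $m/(n-1)$, and into $V_2$ otherwise. With the same probability, put both elements of a pair $\{c,c^{-1}\}$ of nontrivial colours into $C_1$; otherwise put a random one of them into $C_2$. After altering $\nu n$ decisions, we have a typical family with $|V_1|=|C_1|=m$ and $|V_2|=2|C_2|=2k$. As $\sum C_1=0$, Theorem \ref{techTheo} realizes the longer cycles on $V_1$ with colour set $C_1$.

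Finally, let $F$ consist of $k$ disjoint arcs. It has no rare vertices. For $(V_2,C_2)$, condition (a) asks that the set $S$ of the $k$ labels of the heads satisfy $2\sum S=\sum V_2+\sum C_2$. Since $|A|$ is odd, this prescribes $\sum S$. Split $V_2$ into parts of sizes $k-3$ and $k+3$ that form a typical family. By Lemma \ref{typicalLem}(3), the second part contains three distinct labels of any given sum. Adding a suitable triple to the first part gives $S$. So $F$ has a $(V_2,C_2)$-labelling by Theorem \ref{techTheo}. Its arcs and their reverses form $k$ cycles of length $2$ with colour set $C_2\cup C_2^{-1}$, which completes the orthomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fieldTheo}]
Necessity was shown at the start of the proof of Theorem \ref{groupTheo}. Sufficiency follows from that theorem for even $q$, and from Theorem \ref{oddTheo} for odd $q$.
\end{proof}

\section{Concluding remarks}\label{sec6}

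\subsection{Decompositions of complete graphs}

Ringel's conjecture, proved for large $m$ in \cite{MPS,KS}, states that every tree with $m$ edges decomposes $K_{2m+1}$. The analogous statement for arbitrary graphs fails for infinitely many $m$, since for a complete graph it asserts the existence of a projective plane. For bounded degree, it is true.

\begin{scorollary}
Let $H$ be a graph with $m$ edges, no isolated vertices and maximum degree at most $\Delta$, where $m$ is large enough in terms of $\Delta$. For every group $G$ of order $2m+1$, the edges of the complete graph on $G$ are partitioned by the left translates of a copy of $H$.
\end{scorollary}

\begin{proof}
Orient $H$ arbitrarily, and add isolated vertices to obtain a graph $F$ with $2m+1$ vertices. Take $\eps=-1$, the relation (R1) and $V=G$. By Lemma \ref{typicalLem}, there is a set $C$ containing one element of each pair $\{c,c^{-1}\}$ with $c\neq1$ such that $\{V,C\}$ is typical.

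Independent random labels on the rare vertices are, with probability $1-o(1)$, distinct and such that the arcs between rare vertices have unrelated colours. Extend such a choice to a bijection $\varphi_0$. Inverting boundedly many elements of $C$ gives (b), and (c) is automatic. By Lemma \ref{typicalLem}(3), $C$ contains three further colours of any given sum $s$. Inverting them changes $\sum C$ by $-2s$, so we can also achieve (a). Theorem \ref{techTheo} now gives a $(V,C)$-labelling. Each edge of the complete graph has exactly one orientation with colour in $C$, and hence lies in exactly one left translate of the labelled graph.
\end{proof}

\subsection{Permutations with many short cycles}\label{subsecShort}

Our results do not settle Question \ref{mainQues} in general when there are very many short cycles. New obstructions appear in that range.

Let $G=\IZ/4\IZ\times(\IZ/2\IZ)^d$ have order $n\geq8$, and let $N=\{x:2x=0\}$, a subgroup of index $2$. Suppose that an orthomorphism has $n/4$ cycles of length $2$. They use all colours outside $N$ and occupy $n/4$ points of each coset of $N$. Every other cycle lies within a coset, so it has length at most $n/4$. Thus the type with one fixed point, $n/4$ cycles of length $2$ and one cycle of length $n/2-1$ does not occur, although $G$ can be partitioned into zero-sum sets of these sizes.

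Next, let $f$ be a complete mapping of $\IF_p$, for an odd prime $p$, whose set $S$ of moved points is nonempty. Then $|S|\geq\log_4p$. Indeed, $x+f(x)=2g(x)$ on $S$ for some permutation $g$ of $S$. If $p>4^{|S|}$, the pigeonhole principle lets us rescale $S$ so that it is represented by integers of absolute value below $p/4$. The equations then hold in $\IZ$. Squaring and summing them gives $\sum_{x\in S}(x-f(x))^2=0$, a contradiction.

On the other hand, Theorem \ref{oddTheo}(2) can be applied to the smallest subspace of $\IF_q$ that is large enough to hold the moved points, and the result extended by the identity. So in each fixed odd characteristic, Theorem \ref{fieldTheo}(3) holds whenever the number of moved points exceeds a constant.

\subsection{Open problems}

The two examples above suggest the following.

\begin{squestion}
Is there a constant $c$ such that, for all odd primes $p$, every permutation of $\IF_p$ that moves at least $c\log p$ points and has no $2$-cycles is conjugate to a complete mapping?
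\end{squestion}

\begin{sproblem}
Determine all cycle types of orthomorphisms of large abelian groups of even order, with no bound on the number of $2$-cycles.
\end{sproblem}

We have not made our lower bounds on the group order explicit. Some bound is needed: all orthomorphisms of $\IF_8$ are even permutations \cite{BW}, so none has cycle lengths $1,3,4$.

\begin{sproblem}
Find all prime powers $q$ for which statement (1) or (2) of Theorem \ref{fieldTheo} fails.
\end{sproblem}

\begin{thebibliography}{99}

\bibitem{BWa} A.~Bors and Q.~Wang, Cycle types of complete mappings of finite fields, arXiv:2105.00140.

\bibitem{BWb} A.~Bors and Q.~Wang, Coset-wise affine functions and cycle types of complete mappings, arXiv:2109.03922.

\bibitem{BW} A.~Bors and Q.~Wang, Compositions and parities of complete mappings and of orthomorphisms, arXiv:2207.09642.

\bibitem{BCCSZ} J.~N.~Bray, Q.~Cai, P.~J.~Cameron, P.~Spiga and H.~Zhang, The Hall--Paige conjecture, and synchronization for affine and diagonal groups, \emph{J. Algebra} \textbf{545} (2020), 27--42.

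\bibitem{DP} M.~Delcourt and L.~Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{EGJa} S.~Ehard, S.~Glock and F.~Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} \textbf{29} (2020), 868--885; arXiv:1907.09946.

\bibitem{EGJb} S.~Ehard, S.~Glock and F.~Joos, A rainbow blow-up lemma for almost optimally bounded edge-colourings, arXiv:1907.09950.

\bibitem{Eva09} A.~B.~Evans, The admissibility of sporadic simple groups, \emph{J. Algebra} \textbf{321} (2009), 105--116.

\bibitem{Eva18} A.~B.~Evans, \emph{Orthogonal Latin Squares Based on Groups}, Springer, 2018.

\bibitem{FGT} R.~J.~Friedlander, B.~Gordon and P.~Tannenbaum, Partitions of groups and complete mappings, \emph{Pacific J. Math.} \textbf{92} (1981), 283--293.

\bibitem{Gal} P.~X.~Gallagher, Group characters and commutators, \emph{Math. Z.} \textbf{79} (1962), 122--126.

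\bibitem{GJ} J.~E.~Graver and W.~B.~Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} \textbf{15} (1973), 75--90.

\bibitem{HP} M.~Hall and L.~J.~Paige, Complete mappings of finite groups, \emph{Pacific J. Math.} \textbf{5} (1955), 541--549.

\bibitem{KS} P.~Keevash and K.~Staden, Ringel's tree packing conjecture in quasirandom graphs, arXiv:2004.09947.

\bibitem{Man} H.~B.~Mann, The construction of orthogonal Latin squares, \emph{Ann. Math. Statist.} \textbf{13} (1942), 418--423.

\bibitem{McD} C.~McDiarmid, On the method of bounded differences, in: \emph{Surveys in Combinatorics, 1989}, Cambridge University Press, 1989, 148--188.

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy and B.~Sudakov, A proof of Ringel's conjecture, \emph{Geom. Funct. Anal.} \textbf{31} (2021), 663--720.

\bibitem{Muy} A.~M\"uyesser, Cycle type in Hall--Paige: a proof of the Friedlander--Gordon--Tannenbaum conjecture, arXiv:2303.16157.

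\bibitem{MPa} A.~M\"uyesser and A.~Pokrovskiy, A random Hall--Paige conjecture, \emph{Invent. Math.} \textbf{240} (2025); arXiv:2204.09666.

\bibitem{MPb} A.~M\"uyesser and A.~Pokrovskiy, On the Graham--Sloane harmonious labelling conjecture, arXiv:2509.05280.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, A Dirac-type theorem for $3$-uniform hypergraphs, \emph{Combin. Probab. Comput.} \textbf{15} (2006), 229--251.

\bibitem{SC} N.~L.~Schimanski and J.~S.~Caughman IV, Cycle structures of orthomorphisms extending partial orthomorphisms of Boolean groups, \emph{Electron. J. Combin.} \textbf{23}(3) (2016), P3.41.

\bibitem{Wil} S.~Wilcox, Reduction of the Hall--Paige conjecture to sporadic simple groups, \emph{J. Algebra} \textbf{321} (2009), 1407--1428.

\end{thebibliography}

\end{document}
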